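\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\hin}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diag}{diag}

\title{Closed Lagrangian self-shrinkers of large genus in $\C^2$}
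\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Lagrangian self-shrinker is a Lagrangian submanifold that contracts homothetically under the mean curvature flow. Many closed examples in $\C^2$ are known, but they are all tori or Klein bottles. We construct closed orientable examples of every sufficiently large genus. More generally, all but finitely many of the closed connected surfaces that admit a Lagrangian immersion into $\C^2$ admit a self-shrinking one. The proof rests on the weighted harmonicity of the Maslov form, which yields the self-shrinker equation and also excludes branch points.
\end{abstract}

\section{Introduction}

\subsection{Lagrangian self-shrinkers in $\C^2$}
Write $\hin{z}{z'}=\bar z_1z_1'+\bar z_2z_2'$ for the Hermitian product of $\C^2$. An immersion $X:\Sigma\to\C^2$ of a surface is \emph{Lagrangian} if the Liouville form
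\[
\lambda=\Im\hin{X}{\dif X}
\]
is closed. It is a \emph{self-shrinker} if its mean curvature vector satisfies
\[
\mathbf H=-X^{\perp}.
\]
Lagrangian self-shrinkers are the models for Type I singularities of the Lagrangian mean curvature flow. On a Lagrangian surface $\mathbf H=i\nabla\theta$, where $\theta$ is the locally defined Lagrangian angle. The \emph{Maslov form} $\mu=\dif\theta$ is defined globally, even if $\Sigma$ is not orientable, and the self-shrinker equation is equivalent to $\mu=\lambda$.

\subsection{Topology of closed Lagrangian self-shrinkers}
Which closed surfaces occur as Lagrangian self-shrinkers in $\C^2$? Two obstructions are known. First, a Lagrangian immersion trivializes $T\Sigma\otimes\C$. Hence $w_1(\Sigma)^2=0$, and the Euler characteristic $\chi(\Sigma)$ is even. The second obstruction is due to Smoczyk \cite{Sm}.

\begin{known}[Smoczyk]
There is no Lagrangian self-shrinking immersion of $\mathbb S^2$ into $\C^2$.
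\end{known}

\begin{rem}
Chen and Ma \cite{CM1} extended this to branched immersions. They also proved a compactness theorem for closed Lagrangian self-shrinkers of arbitrary genus, and they studied the case of tori further in \cite{CM2}.
\end{rem}

For $\chi=0$ there are many examples: products of Abresch--Langer curves \cite{AL}, the equivariant tori of Anciaux \cite{An}, the tori and Klein bottles of Lee and Wang \cite{LW} (see also \cite{CL1}), the compact examples of Joyce, Lee and Tsui \cite{JLT}, and the recent tori of Chen \cite{Ch}. All of them come from ordinary differential equations.

Much of the remaining literature characterizes the simplest example, the Clifford torus $\mathbb S^1\times\mathbb S^1$. See \cite{CL2,LiW} for characterizations by curvature, and \cite{LL} for stability results. A recent theorem of this kind is the following \cite{LY}.

\begin{known}[Lee--Yeon]
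The Clifford torus has the least area among closed oriented immersed Lagrangian self-shrinkers in $\C^2$.
\end{known}

To our knowledge it has remained open whether any closed Lagrangian self-shrinker in $\C^2$ has $\chi<0$, and in particular whether there is one of genus at least two. The closest existence result that we know concerns a different equation: Haskins and Kapouleas \cite{HK} constructed minimal Legendrian surfaces of higher genus in $\mathbb S^5$ by gluing.

\subsection{Main results}
We show that, with finitely many exceptions, the parity of $\chi$ is the only obstruction.

\begin{theorem}\label{thm:main}
There is an integer $N$ with the following property. Every closed connected surface $\Sigma$, orientable or not, with $\chi(\Sigma)$ even and $\chi(\Sigma)\le -N$ admits a smooth Lagrangian self-shrinking immersion $X_\Sigma:\Sigma\to\C^2$ that does not factor through a nontrivial covering. In particular, there are closed orientable Lagrangian self-shrinkers in $\C^2$ of every sufficiently large genus.
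\end{theorem}

The construction also controls the size of the examples and the zeros of their mean curvature.

\begin{theorem}\label{thm:more}
There is $\delta_0\in(0,\frac14)$ such that, for every $\delta_*\in(0,\delta_0)$, the integer $N$ and the immersions in Theorem \ref{thm:main} can be chosen with the following properties.
\begin{enumerate}
\item The mean curvature vector vanishes exactly on $X_\Sigma^{-1}(0)$, and this set has two or four points.
\item $\max_\Sigma\abs{X_\Sigma}^2\to\dfrac{2}{1-2\delta_*}$ as $\chi(\Sigma)\to-\infty$.
\end{enumerate}
\end{theorem}

\begin{rem}
We do not compute $N$, and the finitely many surfaces with $-N<\chi<0$ are left undecided. A closed orientable embedded Lagrangian surface in $\C^2$ is a torus, so the orientable examples necessarily have self-intersections.
\end{rem}

The starting point is the idea used by Luo and Sun \cite{LS} for contact stationary Legendrian submanifolds. They treat the equation as the statement that the Maslov form is harmonic, and they obtain rigidity from this form. On a surface, for instance, its zeros are isolated unless it vanishes identically. On a self-shrinker the Maslov form is harmonic with respect to the Gaussian weight (cf.\ \cite{Sm,LZ}). We use this fact to prove existence, in two ways.

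First, we solve the weighted harmonic equation for $\mu$ in place of the equation $\mu=\lambda$. Then $\mu-\lambda$ is harmonic in the ordinary sense, and on a fundamental piece it vanishes as soon as one period does. The same principle relates Hamiltonian stationary and minimal Lagrangian surfaces in \cite{SW}. Second, every branch point is a zero of $\mu$, and every zero of $\mu$ has negative index. On our surfaces the points over the origin account for the whole Euler characteristic, so no other zero can occur.

The fundamental piece is a rectangle cut from a Lee--Wang surface, with one boundary point pulled to the origin so that it becomes a corner of angle $\pi/n$. This is a large deformation in $C^0$. After a singular change of unknowns, however, it changes the equations only by $O(n^{-1/2})$ in suitable Sobolev spaces. We also borrow the Dirac representation of Lagrangian surfaces from H\'elein and Romon \cite{HR}, and the assembly of a closed surface by reflections from Lawson \cite{La}. The reciprocal of the genus was used as a perturbation parameter, by other methods, in the work of Heller, Heller and Traizet \cite{HHT} on Lawson's surfaces.

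\medskip
\textbf{Organization:} Section \ref{sec:pre} introduces the equations and the lemmas on the Maslov form. Section \ref{sec:nondeg} proves that the Lee--Wang rectangles are nondegenerate, and Section \ref{sec:corner} creates the corner. Theorems \ref{thm:main} and \ref{thm:more} are proved in Section \ref{sec:closed}. Section \ref{sec:more} gives two corollaries and a conjecture. The Lee--Wang examples are described in the appendix.

\section{Preliminaries}\label{sec:pre}

From now on $\zeta=t+is$ is a complex coordinate, $\partial=\frac12(\partial_t-i\partial_s)$, and $\nabla,\Div,\Delta$ refer to the flat metric $\dif t^2+\dif s^2$.

\subsection{Conformal Lagrangian maps}
Let $K(z_1,z_2)=i(-\bar z_2,\bar z_1)$. This map is antilinear and satisfies $K^2=-1$, $\hin{z}{Kz}=0$ and $\det(z,Kz)=i\abs z^2$. For a map $X$ into $\C^2$ and a real function $\theta$, put $q=\frac12\abs X^2$ and consider the system
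\begin{align}
X_s&=e^{i\theta}KX_t,\label{eq:CR}\\
\Delta\theta&=\nabla q\cdot\nabla\theta.\label{eq:harm}
\end{align}
Equation \eqref{eq:CR} is equivalent to
\begin{equation}\label{eq:conf}
\hin{X_t}{X_s}=0,\qquad\abs{X_t}=\abs{X_s},\qquad\det(X_t,X_s)=ie^{i\theta}\abs{X_t}^2.
\end{equation}
Thus $X$ is weakly conformal and Lagrangian, with Lagrangian angle $\theta+\pi/2$. Equation \eqref{eq:harm} says that $\Div(e^{-q}\dif\theta)=0$.

By \eqref{eq:conf}, the system is invariant under holomorphic changes of coordinate. It is invariant under antiholomorphic ones if $\theta$ is replaced by $\theta+\pi$. It is also invariant under
\[
(X,\theta)\mapsto(\bar X,\pi-\theta)\qquad\text{and}\qquad(X,\theta)\mapsto(AX,\theta+\arg\det A),\quad A\in U(2).
\]
Combining these symmetries gives the following reflection principle.

\begin{lem}\label{lem:reflect}
Let $X\in W^{1,4}$ and $\theta\in W^{2,3/2}$ solve \eqref{eq:CR}--\eqref{eq:harm} on one side of a straight segment. In each of the following cases they extend across the segment to a solution of the same class.
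\begin{enumerate}
\item On the segment, $\theta=\theta_0$ and $X\in e^{i\phi}\R\times e^{i(\theta_0-\phi)}\R$ for constants $\theta_0,\phi$. The values at the mirror point are $\diag(e^{2i\phi},e^{2i(\theta_0-\phi)})\bar X$ and $2\theta_0-\theta$.
\item On the segment, $\theta$ has zero normal derivative and one component of $X$ vanishes. At the mirror point that component changes sign, while the other component and $\theta$ are unchanged.
\end{enumerate}
\end{lem}
\begin{proof}
The reflected pair is a solution by the symmetries above. The traces of $X$, of $\theta$ and of $\nabla\theta$ from the two sides agree.
\end{proof}

\begin{lem}[cf.\ \cite{HR}]\label{lem:dirac}
Define complex functions $f,g$ by
\begin{equation}\label{eq:fg}
X=\tfrac12e^{i\theta/2}\left(f+g,\ \bar f-\bar g\right).
\end{equation}
Then \eqref{eq:CR} is equivalent to
\begin{equation}\label{eq:dirac}
\partial f+\tfrac i2(\partial\theta)\,g=0,\qquad\bar\partial g+\tfrac i2(\bar\partial\theta)\,f=0.
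\end{equation}
Moreover $q=\frac14(\abs f^2+\abs g^2)$ and $\lambda=q\dif\theta+\frac12\Im(\bar f\dif g+\bar g\dif f)$.
\end{lem}
\begin{proof}
Put $\omega_1=e^{-i\theta/2}\dif X_1$ and $\omega_2=e^{i\theta/2}\dif\bar X_2$. Equation \eqref{eq:CR} reads $\omega_1(\partial_s)=-i\omega_2(\partial_t)$ and $\omega_2(\partial_s)=-i\omega_1(\partial_t)$. Equivalently, $\omega_1+\omega_2=\dif f+\frac i2g\dif\theta$ has type $(0,1)$ and $\omega_1-\omega_2=\dif g+\frac i2f\dif\theta$ has type $(1,0)$. The formulas for $q$ and $\lambda$ follow by substitution.
\end{proof}

\begin{lem}\label{lem:regular}
Let $X$ be bounded and $\theta\in W^{1,6}$ on a disc. Suppose that on the punctured disc $X\in W^{1,4}_{\rm loc}$, $\theta\in W^{2,3/2}_{\rm loc}$, and \eqref{eq:CR}--\eqref{eq:harm} hold. Then $X$ and $\theta$ are smooth on the whole disc.
\end{lem}
\begin{proof}
The gradient of a standard cutoff at scale $r$ around the puncture tends to zero in $L^{6/5}$ as $r\to0$. Since $f$ and $g$ are bounded, \eqref{eq:dirac} therefore holds on the disc in the sense of distributions. Hence $f,g\in W^{1,6}_{\rm loc}$ and $\nabla q\cdot\nabla\theta\in L^3_{\rm loc}$. Since $\nabla\theta\in L^6$, the same cutoffs show that \eqref{eq:harm} holds on the disc. So $\theta\in W^{2,3}_{\rm loc}\subset C^{1,1/3}_{\rm loc}$. Now apply Schauder estimates alternately to \eqref{eq:dirac} and \eqref{eq:harm}.
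\end{proof}

\subsection{The Maslov form}

\begin{lem}\label{lem:maslov}
Let $(X,\theta)$ be a smooth solution of \eqref{eq:CR}--\eqref{eq:harm}, and put $\eta=\dif\theta-\lambda$.
\begin{enumerate}
\item The form $\eta$ is closed and coclosed.
\item If $\theta_s$ and one component of $X$ vanish along a segment $s=\mathrm{const}$, then $\eta(\partial_s)=0$ there.
\item If $\eta=0$, then $X$ is a Lagrangian self-shrinking immersion wherever $\dif X\ne0$.
\end{enumerate}
\end{lem}
\begin{proof}
Differentiate $X_s=e^{i\theta}KX_t$ in $s$ and $X_t=-e^{i\theta}KX_s$ in $t$, and add. This gives
\begin{equation}\label{eq:lapX}
\Delta X=i(\theta_tX_t+\theta_sX_s).
\end{equation}
Hence $\Div\lambda=\Im\hin X{\Delta X}=\nabla q\cdot\nabla\theta=\Delta\theta$. Also $\dif\lambda=0$ by \eqref{eq:conf}. This proves (1).

In (2), $X$ and $X_t$ lie in one coordinate axis. By \eqref{eq:CR}, $X_s$ lies in the other, so $\lambda(\partial_s)=0$.

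For (3), note that $iX_t,iX_s$ is an orthogonal normal frame, and so
\[
\abs{X_t}^2X^\perp=-i\bigl(\lambda(\partial_t)X_t+\lambda(\partial_s)X_s\bigr).
\]
Compare this with \eqref{eq:lapX}, using $\Delta X=\abs{X_t}^2\mathbf H$.
\end{proof}

\begin{rem}\label{rem:approx}
The proof differentiates \eqref{eq:CR} only once. Suppose that a smooth family $(X^\tau,\theta^\tau)$ satisfies \eqref{eq:CR}--\eqref{eq:harm} up to errors that are $O(\tau^2)$ in $C^1$. Then \eqref{eq:conf} and the conclusions (1) and (2) hold up to $O(\tau^2)$.
\end{rem}

\begin{lem}\label{lem:zeros}
Let $\theta$ be a nonconstant smooth solution of \eqref{eq:harm} on a connected domain, with $q$ smooth. In a coordinate $w$ centered at a zero of $\dif\theta$,
\[
\dif\theta=\dif\Re(cw^{d+1})+o(\abs w^d)
\]
for some $c\ne0$ and some integer $d\ge1$. In particular the zero is isolated and has index $-d$.
\end{lem}
\begin{proof}
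The function $u=\partial\theta$ satisfies $\abs{\bar\partial u}\le C\abs u$ locally. By the similarity principle \cite{Ve}, such a function is locally the product of a holomorphic function and a continuous function without zeros. The statement follows.
\end{proof}

Fix $\Theta>0$, and let $R=R_\ell=[0,\Theta]\times[0,\ell]$ in the $(t,s)$-plane.

\begin{lem}\label{lem:rect}
Let $\eta\in L^r(R)$, $r>2$, be a $1$-form that is smooth on $R$ except possibly at one point $\Theta+is_0$ with $0<s_0<\ell$. If $\eta$ is closed and coclosed, and $\eta(\partial_s)=0$ on $\partial R$, then $\eta$ is a constant multiple of $\dif t$.
\end{lem}
\begin{proof}
Write $\eta=\dif\psi$. The function $\psi$ is harmonic, and it is continuous on $R$ because $r>2$. It is therefore constant on each of the sides $t=0$ and $t=\Theta$. After subtracting an affine function of $t$, it vanishes on these sides and has zero normal derivative on the other two. Even reflection and the maximum principle show that it is zero.
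\end{proof}

\section{Nondegeneracy of the Lee--Wang rectangles}\label{sec:nondeg}

From now on $\Theta\in\{\pi,\pi/2,\pi/4\}$, and $\Pi(\phi)$ denotes the Lagrangian plane $e^{i\phi}\R\times e^{i(\Theta-\phi)}\R$. We use the Lee--Wang solutions $X^\delta$ and the associated quantities $\kappa,\rho,\ell(\delta),F^\delta,G^\delta$ from the appendix.

\begin{lem}\label{lem:jacobi}
There is $\delta_0\in(0,\frac14)$ such that the following holds for $0<\delta<\delta_0$, $\ell=\ell(\delta)$ and $q=\frac12\abs{X^\delta}^2$. The only smooth solution on $R$ of
\begin{equation}\label{eq:jacobi}
\Delta v-q_sv_s+2\rho v=0,\qquad v|_{t=0,\Theta}=0,\qquad v_s|_{s=0,\ell}=0
\end{equation}
is $v=0$.
\end{lem}
\begin{proof}
Since $\pi/\Theta$ is an integer, we can expand $v=\sum_kv_k(s)\sin kt$ over positive integers $k\in(\pi/\Theta)\Z$. Each coefficient solves the Neumann problem
\[
-e^q(e^{-q}v_k')'+\bigl(k^2-1-2\delta\cos2\kappa s\bigr)v_k=0\qquad\text{on }[0,\ell].
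\]
For $k\ge2$ the potential is positive, so $v_k=0$.

Let $k=1$. By \eqref{eq:LWdata}, $e^{-q}$ is a strictly increasing function of $\cos2\kappa s$, and $2\kappa\ell=\pi$. Therefore
\[
\int_0^\ell(-2\delta\cos2\kappa s)\,e^{-q}\dif s<0.
\]
Testing with the constant function shows that the first eigenvalue is negative. At $\delta=0$ the operator is $-\dif^2/\dif s^2$ on $[0,\pi]$, whose second Neumann eigenvalue is $1$. By continuity the second eigenvalue is positive for small $\delta$. So zero is not an eigenvalue.
\end{proof}

Let $\mathcal X$ be the real affine Banach space of all $U=(F,G,\theta,\delta)$ with
\[
F,G\in W^{1,4}(R,\C),\qquad\theta\in W^{2,3/2}(R),\qquad\delta\in\R,
\]
subject to the boundary conditions
\begin{equation}\label{eq:BC}
\begin{aligned}
&F,G\in\R,\ \theta=0&&\text{on }t=0,\qquad&&F=G,\ \theta_s=0&&\text{on }s=0,\\
&F,G\in\R,\ \theta=\Theta&&\text{on }t=\Theta,&&F=-G,\ \theta_s=0&&\text{on }s=\ell.
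\end{aligned}
\end{equation}
Let $\mathcal Y=L^4(R,\C^2)\times L^{3/2}(R)\times\R$. We shall use the Sobolev embeddings
\begin{equation}\label{eq:sob}
W^{1,4}\subset C^{0,1/2},\qquad W^{2,3/2}\subset W^{1,6},\qquad W^{1,2}\subset L^{12}.
\end{equation}
Write $[\,\cdot\,]$ for the mean value over $R'=[0,\Theta]\times[0,\ell/8]$. With $q=\frac14(\abs F^2+\abs G^2)$, define a polynomial map $\mathcal F_0:\mathcal X\to\mathcal Y$ by
\begin{equation}\label{eq:F0}
\mathcal F_0(U)=\begin{pmatrix}
\partial F+\frac i2\delta F+\frac i2(\partial\theta)G\\[3pt]
\bar\partial G+\frac i2\delta G+\frac i2(\bar\partial\theta)F\\[3pt]
\Delta\theta-\nabla q\cdot\nabla\theta\\[3pt]
\bigl[q\theta_t+\frac12\Im(\bar FG_t+\bar GF_t)+\delta\Re(\bar FG)\bigr]-1
\end{pmatrix}.
\end{equation}
To each $U$ associate the map $X$ given by \eqref{eq:fg} with $f=e^{i\delta t}F$ and $g=e^{i\delta t}G$. It sends the sides $t=0$, $t=\Theta$, $s=0$, $s=\ell$ into
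\[
\R^2,\qquad\Pi\bigl((\tfrac12+\delta)\Theta\bigr),\qquad\C\times\{0\},\qquad\{0\}\times\C,
\]
respectively. By Lemma \ref{lem:dirac} and $[\theta_t]=1$, the equation $\mathcal F_0(U)=0$ is equivalent to \eqref{eq:CR}, \eqref{eq:harm} and $[\eta(\partial_t)]=0$. In particular $U^\delta=(F^\delta,G^\delta,t,\delta)$ is a zero of $\mathcal F_0$ when $\ell=\ell(\delta)$.

\begin{prop}\label{prop:iso}
If $0<\delta<\delta_0$ and $\ell=\ell(\delta)$, then $D\mathcal F_0(U^\delta)$ is an isomorphism.
\end{prop}
\begin{proof}
\emph{Step 1: the operator is Fredholm of index zero.}
Given $F,G$ satisfying \eqref{eq:BC}, put $\Psi(t,s)=G(t,s)$ for $s\ge0$ and $\Psi(t,s)=F(t,-s)$ for $s\le0$. Extend $\Psi$ to the plane by
\[
\Psi(-t,s)=\overline{\Psi(t,s)},\qquad\Psi(t+2\Theta,s)=\Psi(t,s),\qquad\Psi(t,s+2\ell)=-\Psi(t,s).
\]
This identifies $(F,G)\mapsto(\partial F,\bar\partial G)$ with $\bar\partial$ acting on functions with these symmetries. Antiperiodic functions have no constant Fourier mode. So, by the Calder\'on--Zygmund estimate, this operator is an isomorphism from $W^{1,4}$ to $L^4$.

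In the same way, by odd reflection in $t$ and even reflection in $s$, the Laplacian with the homogeneous boundary conditions is an isomorphism from $W^{2,3/2}$ to $L^{3/2}$. Hence the triangular operator
\[
(\dot F,\dot G,\dot\theta,\dot\delta)\mapsto\bigl(\partial\dot F,\ \bar\partial\dot G,\ \Delta\dot\theta-\partial_t\dot q,\ \dot\delta\bigr),\qquad\dot q=\tfrac12\Re(F^\delta\dot F+G^\delta\dot G),
\]
is an isomorphism. It differs from $D\mathcal F_0(U^\delta)$ by a compact operator.

\emph{Step 2: a kernel element preserves the equation $\dif\theta=\lambda$.}
Let $\dot U=(\dot F,\dot G,\dot\theta,\dot\delta)$ be in the kernel. The reflections of Step 1 preserve the three differential equations in \eqref{eq:F0}, and they extend $U^\delta$ smoothly. Thus $\dot U$ extends to a solution of the linearized equations on the plane. The third equation gives $\dot\theta\in W^{2,4}_{\rm loc}$, the first two then give $\dot F,\dot G\in W^{2,4}_{\rm loc}$, and so on. Hence $\dot U$ is smooth on $R$.

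Let $\dot X$ and $\dot\eta$ be the derivatives at $\tau=0$ of the maps and forms associated with $U^\delta+\tau\dot U$. By Remark \ref{rem:approx}, $\dot\eta$ is closed and coclosed, and $\dot\eta(\partial_s)=0$ on $s=0,\ell$. On $t=0,\Theta$ we have $\eta(\partial_s)=0$ for every $\tau$, because $\theta$ is constant there and $X$ lies in a Lagrangian plane through the origin. Finally $[\dot\eta(\partial_t)]=0$. Lemma \ref{lem:rect} gives $\dot\eta=0$.

\emph{Step 3: reduction to \eqref{eq:jacobi}.}
Write $X=X^\delta$, and define real functions $\alpha_j,\beta_j$ by
\[
Y:=\dot X-\dot\delta\,\partial_\delta X^\delta=(\alpha_1+i\beta_1)X_t+(\alpha_2+i\beta_2)X_s.
\]
Every member of the family $X^\delta$ solves \eqref{eq:CR} with $\theta=t$ and has $\lambda=\dif t$. So $(Y,\dot\theta)$ solves the linearizations of \eqref{eq:CR} and of $\dif\theta=\lambda$. The second of these is
\[
\dif\dot\theta=\dif\Im\hin XY-2\Im\hin{\dif X}{Y}.
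\]
Hence the function $v=\frac12(\Im\hin XY-\dot\theta)$ satisfies
\begin{equation}\label{eq:dv}
\dif v=\Im\hin{\dif X}Y=\rho(\beta_1\dif t+\beta_2\dif s).
\end{equation}
Now differentiate $\theta+\pi/2=\arg\det(X_t,X_s)$, and use $\Delta X=iX_t$. This gives
\begin{equation}\label{eq:thetadot}
\rho\dot\theta=\Im\bigl(\hin{X_t}{Y_t}+\hin{X_s}{Y_s}\bigr)=\Delta v-\Im\hin{\Delta X}Y=\Delta v+\rho\alpha_1.
\end{equation}
By \eqref{eq:LWdata} we have $\Im\hin XY=\alpha_1+q_s\beta_2$. Substituting this and \eqref{eq:thetadot} in the definition of $v$ gives $2\rho v=q_sv_s-\Delta v$, which is the equation in \eqref{eq:jacobi}.

We check the boundary conditions. On $t=0$ and on $t=\Theta$, the map associated with $U^\delta+\tau\dot U$ and the map $X^{\delta+\tau\dot\delta}$ take values in the same Lagrangian plane. So $X$ and $Y$ lie in a common Lagrangian plane there. Since also $\dot\theta=0$, we get $v=0$.

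On $s=0$, the second component of $Y$ vanishes and $X_t$ spans $\C\times\{0\}$. On $s=\ell$, the vector $X_t$ spans $\{0\}\times\C$, and differentiating $X_1^\delta(t,\ell(\delta))=0$ in $\delta$ gives $Y_1=\dot\delta\,\ell'(\delta)\,\partial_sX_1$. Therefore
\begin{equation}\label{eq:alpha2}
\alpha_2+i\beta_2=0\quad\text{on }s=0,\qquad\alpha_2+i\beta_2=\dot\delta\,\ell'(\delta)\quad\text{on }s=\ell.
\end{equation}
In particular $v_s=\rho\beta_2=0$ on both sides. By Lemma \ref{lem:jacobi}, $v=0$.

\emph{Step 4: the tangential part vanishes.}
By \eqref{eq:dv} and \eqref{eq:thetadot}, $\beta_1=\beta_2=0$ and $\alpha_1=\dot\theta$. The tangential variation $Y$ preserves conformality to first order, so $\alpha_1+i\alpha_2$ is holomorphic. Thus $\dot\theta$ is harmonic, and its boundary conditions force $\dot\theta=0$. Then $\alpha_2$ is constant. Since $\ell'(\delta)\neq0$, \eqref{eq:alpha2} gives $\alpha_2=0$ and $\dot\delta=0$. Hence $\dot X=0$, and so $\dot U=0$.
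\end{proof}

\section{Self-shrinking pieces with a corner at the origin}\label{sec:corner}

Fix $\delta_*\in(0,\delta_0)$. This section proves the following existence result.

\begin{prop}\label{prop:piece}
Let $\phi_n\to(\frac12+\delta_*)\Theta$ be a sequence of real numbers. For every sufficiently large $n$ there are $\ell>0$, a point $\zeta_0=\Theta+is_0$ with $0<s_0<\ell$, and a continuous pair $(X,\theta)$ on $R_\ell$ with the following properties.
\begin{enumerate}
\item On $R_\ell\setminus\{\zeta_0\}$ the pair is smooth and satisfies \eqref{eq:CR}, \eqref{eq:harm} and $\dif\theta=\lambda$. The function $\theta$ lies in $W^{2,3/2}(R_\ell)$ and satisfies its boundary conditions in \eqref{eq:BC}.
\item The five boundary arcs
\[
\{t=0\},\quad\{s=0\},\quad\{t=\Theta,\,s\le s_0\},\quad\{t=\Theta,\,s\ge s_0\},\quad\{s=\ell\}
\]
are mapped into $\R^2$, $\C\times\{0\}$, $\Pi(\phi_n)$, $\Pi(\phi_n+\frac\pi n)$, $\{0\}\times\C$, respectively.
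\item Let $w=(\zeta_0-\zeta)^{1/n}$ and $\phi'=\phi_n+\frac{\pi}{2n}$. For some $c>0$,
\begin{equation}\label{eq:vertex}
X=c\bigl(e^{i\phi'}\bar w,\ e^{i(\Theta-\phi')}w\bigr)+o(\abs w)\qquad\text{as }\zeta\to\zeta_0.
\end{equation}
\item $\max\abs X^2\to2/(1-2\delta_*)$ as $n\to\infty$.
\end{enumerate}
\end{prop}

\subsection{A singular change of unknowns}
Let $\ell_*=\ell(\delta_*)$, and let $s_*\in(\ell_*/3,\ell_*/2)$ be the zero of $G^{\delta_*}$. Let $p=(\ell,s_0)$ range over a small closed disc $D$ centered at $p_*=(\ell_*,s_*)$. We identify the function spaces on $R_\ell$ with those on $R_{\ell_*}$ by rescaling $s$. The map \eqref{eq:F0} on $R_\ell$ is now denoted by $\mathcal F_{0,p}$. It depends smoothly on $\ell$ and is independent of $s_0$.

Put $\zeta_0=\Theta+is_0$ and $\xi=\zeta_0-\zeta$, so that $\abs{\arg\xi}\le\pi/2$ on $R\setminus\{\zeta_0\}$. Fix two smooth cutoff functions with values in $[0,1]$. The function $h_1(t)$ vanishes near $t=0$ and equals $1$ near $t=\Theta$. The function $h_2(\zeta)$ is supported in the disc of radius $\frac14$ about $\Theta+is_*$ and equals $1$ near its center. Define
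\[
L=m+ih_1\arg\xi,\qquad m=h_2\log\abs\xi.
\]
For $D$ small, these functions have the following properties.
\begin{itemize}
\item $L=\log\xi$ near $\zeta_0$. Hence $\bar\partial L$, extended by zero at $\zeta_0$, is smooth in $(\zeta,p)$.
\item $m\le0$ on $R$, and $m=0$ on $R'$ and on $s=\ell$.
\item $\Im L=0$ on $t=0$. On $t=\Theta$, $\Im L=\pi/2$ for $s<s_0$ and $\Im L=-\pi/2$ for $s>s_0$.
\end{itemize}

For $0<\varepsilon\le\frac1{16}$ we seek solutions of \eqref{eq:dirac} of the form
\begin{equation}\label{eq:gauge}
f=e^{i\delta t+\varepsilon\bar L}F,\qquad g=e^{i\delta t-\varepsilon L}G.
\end{equation}
For $g$ to be bounded we need $G(\zeta_0)=0$. This condition will be imposed last, by the choice of $p$. Until then we work with the linear operators
\[
TF=e^{2\varepsilon m}F,\qquad SG=G+(e^{-2\varepsilon m}-1)\bigl(G-G(\zeta_0)\bigr).
\]
Note that $SG=e^{-2\varepsilon m}G$ if $G(\zeta_0)=0$. Put $q_\varepsilon=\frac14\Re(\bar F\,TF+\bar G\,SG)$ and
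\begin{equation}\label{eq:Feps}
\mathcal F_{\varepsilon,p}(U)=\begin{pmatrix}
\partial F+\bigl(\frac i2\delta+\varepsilon\overline{\bar\partial L}\bigr)F+\frac i2(\partial\theta)\,SG\\[3pt]
\bar\partial G+\bigl(\frac i2\delta-\varepsilon\bar\partial L\bigr)G+\frac i2(\bar\partial\theta)\,TF\\[3pt]
\Delta\theta-\nabla q_\varepsilon\cdot\nabla\theta\\[3pt]
\bigl[q_\varepsilon\theta_t+\frac12\Im(\bar FG_t+\bar GF_t)+(\delta-\varepsilon\Im L_t)\Re(\bar FG)\bigr]-1
\end{pmatrix}.
\end{equation}
Suppose that $\mathcal F_{\varepsilon,p}(U)=0$ and $G(\zeta_0)=0$, and define $X$ by \eqref{eq:gauge} and \eqref{eq:fg}. By Lemma \ref{lem:dirac}, $q_\varepsilon=\frac12\abs X^2$, and $(X,\theta)$ satisfies \eqref{eq:CR}, \eqref{eq:harm} and $[\eta(\partial_t)]=0$.

\begin{lem}\label{lem:small}
The map $\mathcal F_{\varepsilon,p}:\mathcal X\to\mathcal Y$ is polynomial. On every bounded set $\mathcal B\subset\mathcal X$,
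\[
\norm{\mathcal F_{\varepsilon,p}-\mathcal F_{0,p}}_{C^1(\mathcal B)}\le C\sqrt\varepsilon,
\]
with $C$ independent of $\varepsilon$ and of $p\in D$. For fixed $\varepsilon$ and $U$, the value $\mathcal F_{\varepsilon,p}(U)$ is continuous in $p$.
\end{lem}
\begin{proof}
We claim that, as operators from $W^{1,4}$ to $W^{1,2}$,
\begin{equation}\label{eq:TS}
\norm{T-1}+\norm{S-1}\le C\sqrt\varepsilon.
\end{equation}
The function $m-\log\abs\xi$ is bounded, and $\abs{\nabla m}\le C/\abs\xi$. The inequality $\abs{e^x-1}\le\abs xe^{\abs x}$ gives $\norm{e^{\pm2\varepsilon m}-1}_{L^4}\le C\varepsilon$. This bounds all the terms in which the exponential is not differentiated. The remaining term for $T$ is $F\,\nabla e^{2\varepsilon m}$, where $F$ is bounded and
\[
\norm{\nabla e^{2\varepsilon m}}_{L^2}^2\le C\varepsilon^2\int_0^1r^{4\varepsilon-1}\dif r\le C\varepsilon.
\]
For the remaining term for $S$, the embedding into $C^{0,1/2}$ gives
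\[
\abs{\nabla e^{-2\varepsilon m}}\,\abs{G-G(\zeta_0)}\le C\varepsilon\abs\xi^{-\frac12-2\varepsilon}\norm G_{W^{1,4}},
\]
and $\abs\xi^{-1/2-2\varepsilon}$ is uniformly bounded in $L^2$. This proves \eqref{eq:TS}.

Multiplication is bounded from $W^{1,4}\times W^{1,2}$ to $W^{1,2}$. So $q_\varepsilon-\frac14(\abs F^2+\abs G^2)$ is a quadratic map into $W^{1,2}$ of norm at most $C\sqrt\varepsilon$. Now use \eqref{eq:sob} and H\"older's inequality. The relevant products are $L^6\cdot L^{12}\subset L^4$ in the first two rows of \eqref{eq:Feps}, and $L^2\cdot L^6\subset L^{3/2}$ in the third. The terms containing $\bar\partial L$, and the change in the last row, are $O(\varepsilon)$. Thus $\mathcal F_{\varepsilon,p}-\mathcal F_{0,p}$ is a polynomial of degree at most three whose multilinear coefficients have norm at most $C\sqrt\varepsilon$.

Finally fix $\varepsilon$ and $U$, and let $p_j\to p$. Then $TF$, $SG$ and their gradients converge almost everywhere. They are pointwise bounded by a constant times
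\[
\abs{\nabla F}+\abs\xi^{-2\varepsilon}\abs{\nabla G}+\abs\xi^{2\varepsilon-1},
\]
so they are bounded in $L^r$ for some $r=r(\varepsilon)>2$. By Vitali's theorem $TF$ and $SG$ converge in $W^{1,2}$. The product estimates above now give the continuity in $p$.
\end{proof}

\subsection{Solution of the perturbed system}

\begin{proof}[Proof of Proposition \ref{prop:piece}]
\emph{Step 1: solving for fixed $p$.}
By Proposition \ref{prop:iso}, $\mathcal A=D\mathcal F_{0,p_*}(U^{\delta_*})$ is invertible. Let $\delta(\ell)$ be the inverse of the function $\ell(\delta)$, $\delta>0$. Choose a small closed ball $\mathcal B$ about $U^{\delta_*}$, and then shrink $D$. We can arrange that, for all $p\in D$, we have $U^{\delta(\ell)}\in\mathcal B$ and the map
\[
U\mapsto U-\mathcal A^{-1}\mathcal F_{0,p}(U)
\]
is $\frac14$-Lipschitz and sends $\mathcal B$ into the concentric ball of half the radius.

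By Lemma \ref{lem:small}, for small $\varepsilon$ the map $U\mapsto U-\mathcal A^{-1}\mathcal F_{\varepsilon,p}(U)$ is a $\frac12$-contraction of $\mathcal B$. Its fixed point $U_{\varepsilon,p}$ is a zero of $\mathcal F_{\varepsilon,p}$. It depends continuously on $p$ and satisfies
\begin{equation}\label{eq:close}
\norm{U_{\varepsilon,p}-U^{\delta(\ell)}}\le C\sqrt\varepsilon.
\end{equation}

\emph{Step 2: choosing $p$.}
Write $U_{\varepsilon,p}=(F,G,\theta,\delta)$. By \eqref{eq:BC}, $G(\zeta_0)$ is real. So
\[
\Phi_\varepsilon(p)=\bigl(\delta,\,G(\zeta_0)\bigr)
\]
defines a continuous map $D\to\R^2$. By \eqref{eq:close}, it converges uniformly as $\varepsilon\to0$ to
\[
\Phi_0(\ell,s_0)=\bigl(\delta(\ell),\,G^{\delta(\ell)}(s_0)\bigr).
\]
We have $\Phi_0(p_*)=(\delta_*,0)$. By \eqref{eq:marked}, the Jacobian determinant of $\Phi_0$ at $p_*$ is $-\delta'(\ell_*)\ne0$. So we may assume that $\Phi_0$ is a diffeomorphism of $D$ onto its image. By the homotopy invariance of the Brouwer degree, $\Phi_\varepsilon(D)$ contains a fixed neighborhood of $(\delta_*,0)$ for all small $\varepsilon$.

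Now take $\varepsilon=1/n$, and define $\delta_n$ by $(\frac12+\delta_n)\Theta=\phi_n+\frac\pi{2n}$. Then $\delta_n\to\delta_*$. For large $n$ there is therefore $p_n\in D$ with $\Phi_{1/n}(p_n)=(\delta_n,0)$. Necessarily $p_n\to p_*$, and so $U_{1/n,p_n}\to U^{\delta_*}$. Define $(X,\theta)$ from $U_{1/n,p_n}$ by \eqref{eq:gauge} and \eqref{eq:fg}.

\emph{Step 3: properties of the solution.}
The pair satisfies \eqref{eq:CR}, \eqref{eq:harm} and $[\eta(\partial_t)]=0$. By \eqref{eq:BC} and the properties of $L$, the functions $f,g$ are real on $t=0$, equal on $s=0$ and opposite on $s=\ell$. On $t=\Theta$ they lie in $e^{i(\delta_n\Theta\mp\pi/2n)}\R$, with the upper sign for $s<s_0$. This gives (2).

Near $\zeta_0$ we have $f=e^{i\delta_nt}\bar wF$. Since $G(\zeta_0)=0$, we also have $\abs g\le C\abs\xi^{1/2-1/n}=o(\abs w)$. This gives (3) with $c=F(\zeta_0)/2$, which tends to $1$ by \eqref{eq:marked}. In particular $X$ is continuous on $R$.

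By Lemmas \ref{lem:reflect} and \ref{lem:regular}, the pair is smooth on $R\setminus\{\zeta_0\}$; at the four corners of $R$ we reflect twice. Moreover
\[
\abs{\nabla X}\le C\bigl(\abs{\nabla\theta}+\abs{\nabla F}+\abs\xi^{-1/n}\abs{\nabla G}+\abs\xi^{1/n-1}\bigr),
\]
so $\eta\in L^r(R)$ for some $r>2$. By Lemma \ref{lem:maslov} and (2), $\eta$ is closed and coclosed, and $\eta(\partial_s)=0$ on $\partial R$. Lemma \ref{lem:rect} and $[\eta(\partial_t)]=0$ give $\eta=0$. This proves (1).

Finally, $2\abs X^2=e^{2m/n}\abs F^2+e^{-2m/n}\abs G^2$. Here $e^{2m/n}\le1$, and on the support of $m$,
\[
0\le(e^{-2m/n}-1)\abs G^2\le C\bigl(\abs\xi^{-2/n}-1\bigr)\abs\xi\to0
\]
uniformly. Hence $\limsup\max\abs X^2\le\max\abs{X^{\delta_*}}^2=2/(1-2\delta_*)$. The last maximum is attained on the side $s=\ell_*$, and $m=0$ on the corresponding side of $R_\ell$. This proves (4).
\end{proof}

\section{Closed Lagrangian self-shrinkers of large genus}\label{sec:closed}

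Let $(X,\theta)$ be given by Proposition \ref{prop:piece}, and assume that $\phi=\phi_n$ is a rational multiple of $\pi$. Regard $R$ as a pentagon with fifth vertex $\zeta_0$. To each side we attach the reflection of $\C^2$ in the plane that contains its image. In the order of Proposition \ref{prop:piece}(2), these are
\[
C,\qquad P,\qquad QC,\qquad\gamma QC,\qquad-P,
\]
where $C$ is complex conjugation and
\[
P=\diag(1,-1),\qquad Q=\diag\bigl(e^{2i\phi},e^{2i(\Theta-\phi)}\bigr),\qquad\gamma=\diag\bigl(e^{2\pi i/n},e^{-2\pi i/n}\bigr).
\]
They generate the finite group $W=\Gamma\rtimes\langle C\rangle$, where $\Gamma=\langle Q,\gamma,P,-P\rangle$ consists of diagonal matrices. The two reflections at a corner of the rectangle generate a group of order $4$. The two reflections at $\zeta_0$ generate a dihedral group of order $2n$, whose rotation subgroup is $\langle\gamma\rangle$.

Let $\Sigma$ be the quotient of $W\times R$ obtained by identifying $(A,\zeta)$ with $(AB,\zeta)$ whenever $\zeta$ lies on a side with reflection $B$. This is a closed connected surface on which $W$ acts. The formula $(A,\zeta)\mapsto AX(\zeta)$ defines a continuous equivariant map, which we again call $X:\Sigma\to\C^2$.

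We call the points of $\Sigma$ that come from $\zeta_0$ the \emph{centers}. Their number is
\[
k=\frac{\abs W}{2n}=\frac{\abs\Gamma}n.
\]
There are $\abs W$ faces, $5\abs W/2$ edges and $\abs W+k$ vertices, so
\begin{equation}\label{eq:euler}
\chi(\Sigma)=k-\tfrac12\abs W=-k(n-1).
\end{equation}
The coordinate $\zeta$, extended by reflection, gives conformal charts away from the centers. Around a center we use $w=(\zeta_0-\zeta)^{1/n}$, extended by reflection to the $2n$ adjacent sectors. These charts make $\Sigma$ a smooth surface with a conformal structure.

\begin{prop}\label{prop:closed}
The map $X:\Sigma\to\C^2$ is a smooth Lagrangian self-shrinking immersion. Both $X^{-1}(0)$ and the zero set of $\mathbf H$ equal the set of centers. Moreover $X$ does not factor through a nontrivial covering.
\end{prop}
\begin{proof}
\emph{Smoothness.} Away from the centers this follows from Lemmas \ref{lem:reflect} and \ref{lem:regular}. By equivariance it suffices to treat the center $O$ represented by $(1,\zeta_0)$. Around $O$, extend $\theta-\Theta$ by odd reflection. The result is single valued, and it is invariant under $w\mapsto e^{2\pi i/n}w$. The pair $(X,\theta)$ is continuous on the $w$-disc and solves \eqref{eq:CR}--\eqref{eq:harm} on the punctured disc. Since $\abs{\dif\zeta/\dif w}$ is bounded, $\theta$ belongs to $W^{1,6}$ in the coordinate $w$ as well. So Lemma \ref{lem:regular} applies.

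It follows that $\lambda$ is a smooth form on $\Sigma$. In each chart it equals $\dif\theta$, where $(X,\theta)$ is a smooth solution of \eqref{eq:CR}--\eqref{eq:harm}.

\emph{Absence of branch points.} The form $\lambda$ is not identically zero, because $\theta$ takes the values $0$ and $\Theta$ on $R$. By Lemma \ref{lem:zeros}, it has finitely many zeros, with orders $d_j\ge1$. The Poincar\'e--Hopf theorem and \eqref{eq:euler} give
\[
\sum_jd_j=k(n-1).
\]
Each center is a zero of $\lambda$, since $X$ vanishes there. At a center the rotational invariance of $\theta$ forces $n\mid d_j+1$, so $d_j\ge n-1$. The $k$ centers therefore exhaust the sum. Each has order exactly $n-1$, and $\lambda$ has no other zero.

Since $\lambda=\Im\hin X{\dif X}$, neither $X$ nor $\dif X$ vanishes away from the centers. At the centers $\dif X\ne0$ by \eqref{eq:vertex}. By Lemma \ref{lem:maslov}(3), $X$ is a Lagrangian self-shrinking immersion. The zeros of $\mathbf H$ are those of $\mu=\lambda$.

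\emph{No factorization.} Suppose that $X$ factors through a covering of degree at least two. Then some point $O'\ne O$ has the same germ of image as $O$. It is a center, because $X(O')=0$. So $O'=AO$ with $A=\diag(A_1,A_2)\in\Gamma\setminus\langle\gamma\rangle$, and $A$ preserves the germ of the image at $O$.

In particular $A$ preserves the tangent plane in \eqref{eq:vertex}. Hence $A_1=\bar A_2$, and $A$ induces a local diffeomorphism at $O$ with linear part $w\mapsto A_2w$. This diffeomorphism preserves $\lambda$, whose leading term is $\dif\Re(c'w^n)$ with $c'\ne0$. Therefore $A_2^n=1$ and $A\in\langle\gamma\rangle$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:more}]
An orientation of $\Sigma$ amounts to a choice of signs on the faces that is opposite on adjacent faces. So $\Sigma$ is orientable if and only if some homomorphism $W\to\{\pm1\}$ sends all five reflections to $-1$. Since $C$ acts on $\Gamma$ by inversion, this is equivalent to the existence of a homomorphism $o:\Gamma\to\{\pm1\}$ with
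\begin{equation}\label{eq:orient}
o(Q)=o(\gamma)=1,\qquad o(P)=o(-P)=-1.
\end{equation}
We use the following five choices, in which $j$ is an integer.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c|l}
&\Theta&\phi&n&\abs\Gamma&\text{surface}\\\hline
\text{(a)}&\pi&j\pi/n&\text{even}&2n&\text{orientable, genus }n\\
\text{(b)}&\pi&(j+\frac12)\pi/n&\text{any}&4n&\text{orientable, genus }2n-1\\
\text{(c)}&\pi/2&j\pi/n&\text{even}&2n&\text{nonorientable, }\chi=-2(n-1)\\
\text{(d)}&\pi/2&j\pi/n&\text{odd}&4n&\text{nonorientable, }\chi=-4(n-1)\\
\text{(e)}&\pi/4&j\pi/n&\text{even}&4n&\text{nonorientable, }\chi=-4(n-1)
\end{array}
\]
To verify the table, note that $-1\in\langle\gamma\rangle$ exactly when $n$ is even.

In (a), $Q=\gamma^j$ and $\Gamma=\langle\gamma\rangle\times\langle P\rangle$. In (b), $\langle Q,\gamma\rangle$ is the cyclic group of order $2n$ generated by $\diag(e^{i\pi/n},e^{-i\pi/n})$. It contains $-1$, and $\Gamma$ is its direct product with $\langle P\rangle$. In both cases $o=\det$ satisfies \eqref{eq:orient}.

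In (c) and (d), $Q=\gamma^jP$, which is incompatible with \eqref{eq:orient}. Here $\Gamma=\langle\gamma,-1\rangle\times\langle P\rangle$. In (e), $Q=\gamma^j\diag(1,i)$ and $\Gamma=\langle\gamma\rangle\times\langle\diag(1,i)\rangle$. Then $Q^2=\gamma^{2j}P$, which is again incompatible with \eqref{eq:orient}. In all cases the Euler characteristic follows from \eqref{eq:euler}.

In each row the admissible values of $\phi$ form a progression with difference $\pi/n$. We can therefore choose $\phi_n\to(\frac12+\delta_*)\Theta$, and Propositions \ref{prop:piece} and \ref{prop:closed} apply for all large $n$. Rows (a) and (b) give all large even and odd genera. Rows (c), (d) and (e) give all nonorientable surfaces with $-\chi$ large and congruent to $2\bmod4$, $0\bmod8$ and $4\bmod8$, respectively. This proves Theorem \ref{thm:main}.

In every row $k\in\{2,4\}$. So Theorem \ref{thm:more} follows from Proposition \ref{prop:closed} and Proposition \ref{prop:piece}(4).
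\end{proof}

\section{Further results and a conjecture}\label{sec:more}

On any self-shrinking surface, $\Delta_\Sigma q-\abs{\nabla_\Sigma q}^2=2-\abs X^2$ in the induced metric. So on a closed one the mean of $\abs X^2$ with respect to the weight $e^{-q}$ is $2$. If a closed Lagrangian self-shrinker satisfies $\abs X^2\le2$, then $\abs X^2\equiv2$ and $\mathbf H=-X$. The Maslov form then has no zeros, and $\chi=0$. No bound on the topology survives in any larger ball.

\begin{cor}
Let $\Lambda>2$. All but finitely many closed connected surfaces of even Euler characteristic admit a Lagrangian self-shrinking immersion into $\C^2$ with $\abs{\mathbf H}^2\le\abs X^2<\Lambda$.
\end{cor}
\begin{proof}
Apply Theorem \ref{thm:more} with $2/(1-2\delta_*)<\Lambda$.
\end{proof}

\begin{cor}
Let $M$ be a positive integer. All but finitely many closed connected surfaces of even Euler characteristic admit $M$ Lagrangian self-shrinking immersions into $\C^2$, no two of whose images differ by an element of $O(4)$.
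\end{cor}
\begin{proof}
Apply Theorem \ref{thm:more} with $M$ different values of $\delta_*$. For $-\chi$ large, the resulting values of $\max\abs X$ are distinct.
\end{proof}

The small parameter in the construction is the angle $\pi/n$, and by \eqref{eq:euler} it forces $-\chi$ to be large. The argument therefore gives no information about small genus. We nevertheless expect that there are no further obstructions.

\begin{conj}
A closed connected surface admits a Lagrangian self-shrinking immersion into $\C^2$ if and only if its Euler characteristic is even and nonpositive.
\end{conj}

The conditions are necessary, and the case $\chi=0$ is known. Theorem \ref{thm:main} reduces the conjecture to finitely many surfaces.

\appendix
\section{Examples}

For $0\le\delta<\frac14$ put
\[
a=\tfrac12+\delta,\qquad b=\tfrac12-\delta,\qquad\kappa=\sqrt{ab},\qquad\ell(\delta)=\frac{\pi}{2\kappa}=\frac{\pi}{\sqrt{1-4\delta^2}}.
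\]
Note that $\ell'(\delta)>0$ for $\delta>0$. In conformal coordinates the self-shrinkers of Lee and Wang \cite{LW} are
\[
X^\delta(t,s)=\left(\frac{e^{iat}\cos\kappa s}{\sqrt a},\ \frac{e^{ibt}\sin\kappa s}{\sqrt b}\right).
\]
For rational $\delta$ they close up to tori or Klein bottles,,and $X^0$ parametrizes a Clifford torus. Differentiation shows that $X^\delta_s=e^{it}KX^\delta_t$ and that
\begin{equation}\label{eq:LWdata}
\rho:=\abs{X^\delta_t}^2=\tfrac12+\delta\cos2\kappa s,\qquad q=\frac{1-\rho}{2ab},\qquad\hin{X^\delta}{X^\delta_t}=i,\qquad\hin{X^\delta}{X^\delta_s}=q_s.
\end{equation}
Thus $(X^\delta,t)$ solves \eqref{eq:CR}--\eqref{eq:harm}, and $\lambda=\dif t$. The maximum of $\abs{X^\delta}^2$ is $1/b=2/(1-2\delta)$, attained at $s=\ell(\delta)$.

The functions in \eqref{eq:fg} are $f=e^{i\delta t}F^\delta$ and $g=e^{i\delta t}G^\delta$, where
\[
F^\delta(s)=\frac{\cos\kappa s}{\sqrt a}+\frac{\sin\kappa s}{\sqrt b},\qquad G^\delta(s)=\frac{\cos\kappa s}{\sqrt a}-\frac{\sin\kappa s}{\sqrt b}.
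\]
They satisfy \eqref{eq:BC} with $\ell=\ell(\delta)$. The function $G^\delta$ has exactly one zero in $[0,\ell(\delta)]$, given by $\tan\kappa s=\sqrt{b/a}$. For $\delta>0$ this zero lies in $(\ell(\delta)/3,\ell(\delta)/2)$. At the zero,
\begin{equation}\label{eq:marked}
F^\delta=2,\qquad\partial_sG^\delta=-1.
\end{equation}

\end{document}
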